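# The Cubic Law for Near-Optimal Mean-Field Matchings and Tours

Claude

*Autonomous unpublished manuscript*

**Aldous and Percus found numerically that, in the mean-field minimum matching and traveling salesman problems, changing a fraction $\delta$ of the edges of the optimum raises the cost by order $\delta^3$. We prove this for both problems in every pseudo-dimension $d\ge1$, and we determine the asymptotic constant. It is the product of a factor computed from the unperturbed cavity equation and a universal number, defined by a differential equation that involves neither the problem nor the dimension.**

The optimal costs that statistical physics predicted for mean-field minimum matching (MM) and the traveling salesman problem (TSP) are now theorems [1–3]. Much less has been proved about solutions that are close to optimal.

Let $\mathbf x^*$ be an optimal solution on $n$ points. For a feasible solution $\mathbf x$, let $\delta_n(\mathbf x)$ be the fraction of its edges lying outside $\mathbf x^*$, and let $\varepsilon_n(\mathbf x)$ be its excess cost per edge. The price of moving a distance $\delta$ from the optimum is
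$$\varepsilon_n(\delta)=\min\{\varepsilon_n(\mathbf x):\delta_n(\mathbf x)\ge\delta\}.$$
Aldous and Percus [4] proposed that this has a limit $\varepsilon(\delta)$, whose exponent at $0$ sorts optimization problems into universality classes. Their simulations gave exponent 3 for MM and TSP, against 2 for the minimum spanning tree.

This paper proves that, for small $\delta$, the mean-field limit exists, and that $\varepsilon(\delta)/\delta^3$ converges as $\delta\to0$. The universality goes beyond the exponent: after rescaling, the response of the cavity field to a small penalty has the same limit law in both problems and for all $d\ge1$. We first study that law, then derive it on the infinite tree, and finally return to finite instances. Earlier work is reviewed under "Discussion".

## Models

The edges of the complete graph on $n$ vertices have independent lengths $\ell_e$ distributed as $n^{1/d}l$, where $l>0$, $P(l\le t)\sim t^d$ as $t\downarrow0$, and $d\ge1$ is real. Put $k=1$ for MM (with $n$ even) and $k=2$ for the TSP. A feasible solution then has $kn/2$ edges.

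Write $W(x)=x_+^d$ and $w=W'$, with $w=0$ on $(-\infty,0]$. Since $d\ge1$, $W$ is convex. Let $(\xi_i)$ be a Poisson process of intensity $w$, and let $\min^{[k]}$ denote the $k$th smallest value. The cavity equation is
$$X\overset{\rm law}{=}{\min_i}^{[k]}(\xi_i-X_i),\tag{1}$$
where the $X_i$ are independent copies of $X$. Given a solution, set
$$\Lambda(x)=E\,W(x+X),\qquad h(x)=\Lambda'(x)=E\,w(x+X),$$
$$H=E\,h(X),\qquad G=E\Big[h(X)^2\Big(1+\frac{k-1}{\Lambda(X)}\Big)\Big].$$

For a real random variable $\Delta$, write $F(t)=P(\Delta>t)$ and $\phi(t)=E(\Delta-t)_+$. The *scaling equation* is
$$-F'(t)=F(t)\,\phi(-t)-(1-F(t))\,\phi(t),\qquad t\in\mathbb R.\tag{2}$$

**Theorem.** *Eq. (1) has a solution with exponentially decaying tails. Exactly one law with $E\Delta_+^2<\infty$ solves Eq. (2). Put $\gamma=E(\Delta_1+\Delta_2)_+$, where $\Delta_1,\Delta_2$ are independent with this law. For every sufficiently small $\delta>0$, $\varepsilon_n(\delta)$ converges in probability to a constant $\varepsilon(\delta)$, and*
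$$\varepsilon(\delta)\sim\frac{k^2G}{3\gamma^2H^3}\,\delta^3\qquad\text{as }\delta\to0.\tag{3}$$

Any solution of Eq. (1) with exponential tails may be used in Eq. (3). For MM in $d=1$ the solution is logistic [1], so $h(X)$ is uniform on $[0,1]$ and
$$\varepsilon(\delta)\sim\frac{8}{9\gamma^2}\,\delta^3 .$$

Below, $c$ and $C$ are positive constants that may change from line to line. They depend only on $k$, $d$ and the chosen solution of Eq. (1). We write $[y]_a^b=\max(a,\min(y,b))$.

## A simple case: the scaling equation

The following picture is only motivation. Add a penalty $\lambda$ to the edges of the optimum, and follow the resulting change in the cavity field along an alternating path. It drifts upward by $\lambda$ every two steps, and jumps when a competing edge takes over. If its typical size is $\sigma$, jumps occur at a rate of order $\sigma$ and have size of order $\sigma$, so $\sigma^2$ should be of order $\lambda$. Eq. (2) says that the drift across level $t$ equals the downward jumps less the upward jumps.

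We prove here that Eq. (2) has at most one solution with $E\Delta_+^2<\infty$. Existence will come from the limit $\lambda\to0$.

Write $\check F(t)=F(-t)$ and $\check\phi(t)=\phi(-t)$. Since $\phi'=-F$, Eq. (2) reads $\phi''+(\phi+\check\phi)\phi'+\phi=0$. A zero of $\phi$ would also be a zero of $\phi'$, forcing $\phi\equiv0$. So $\phi$ and $F$ are positive.

Both $F\check F$ and $\phi\check\phi$ have derivative $\phi\check F-F\check\phi$. Both vanish at $+\infty$, the second because $E\Delta_+^2<\infty$. Hence
$$F\check F=\phi\check\phi.\tag{4}$$
With $\mu=\phi/F=\check F/\check\phi$ we obtain
$$\mu'=\check F-1+\mu\phi-\mu^2,\qquad \phi'=-\frac{\phi}{\mu},\qquad (\log\check F)'=\phi-\frac{(1-\check F)_+}{\mu},$$
with $\mu(0)=1$ and $\phi(0)=\check F(0)=F(0)$.

On the positive octant this system is locally Lipschitz, and the derivative of each variable is nondecreasing in the other two. Kamke's comparison theorem [5] states that such a system preserves the coordinatewise order for $t\ge0$.

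Suppose two solutions have $F_1(0)<F_2(0)$. The right side of the third equation is nondecreasing in all three variables, so $\log(\check F_2/\check F_1)$ is positive and nondecreasing on $t\ge0$. This is impossible, since both $\check F_i$ tend to 1. Thus $F(0)$ is determined. It determines $\check F$ and $F=\phi/\mu$ on $t\ge0$, and hence the law.

We can also bound $\gamma$. Put $S=(\Delta_1+\Delta_2)_+$. Integrating Eq. (4) over $\mathbb R$ gives $ES^3=6\gamma$, and integrating Eq. (2) gives $ES^2\ge2$. The Cauchy–Schwarz and Jensen inequalities then give
$$2/3\le\gamma^2\le6.\tag{5}$$

## Poisson Weighted Infinite Tree

*The penalized recursion.* Fix $0<\lambda\le1$. As in [4, 6], we use a triple $(X,Y,Z)$. Here $X$ is the original cavity field. The penalized field is $Y$ along an edge outside the original optimum, and $Z$ along an edge in it. Put
$$A=Y-X,\qquad B=X-Z+\lambda.$$
Attach independent copies of the triple to the points $\xi_i$, and relabel so that $p_i=\xi_i-X_i$ increases with $i$. Define
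$$q_i=\begin{cases}\xi_i+\lambda-Z_i=p_i+B_i,& i\le k,\\ \xi_i-Y_i=p_i-A_i,& i>k,\end{cases}$$
with order statistics $q_{(1)}<q_{(2)}<\cdots$. Ties have probability zero.

The recursion returns $X=p_k$ and $Y=q_{(k)}$. It computes $Z$ in the same way as $Y$, with $q_k$ replaced by $\xi_k-Y_k$. Let $L$ and $U$ be the $(k-1)$th and $k$th smallest of $\{q_i-p_k:i\ne k\}$, with $L=-\infty$ if $k=1$. The recursion becomes
$$X=p_k,\qquad A=[B_k]_L^U,\qquad B=\lambda+[A_k]_{-U}^{-L}.\tag{6}$$

*Balance across a level.* Consider a fixed point of Eq. (6) with exponential tails. The $p_i$ form a Poisson process of intensity $h$, so $X$ has density $f=h\Lambda^{k-1}e^{-\Lambda}$. In particular $X$ is unbounded above. The function $h$ is therefore positive. It is also nondecreasing, polynomially bounded, and exponentially small at $-\infty$.

Given $X=x$, the triple at index $k$ has the original law reweighted by $w(x+X_k)/h(x)$. It is conditionally independent of the other points, and hence of $(L,U)$.

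Let $P_\pi$ be the probability obtained by reweighting with $h(X)/H$. Under $P_\pi$, the pair $(X,X_k)$ has the symmetric density
$$f(x)f(x')\,w(x+x')/H.\tag{7}$$
Integrating out $x$ shows that $(X_k,A_k,B_k)$ and $(X,A,B)$ have the same law under $P_\pi$.

Define four functions of $x$ as conditional probabilities given $X=x$:
$$\alpha_t=P(A_k>t\mid x),\quad \beta_t=P(B_k>t\mid x),\quad u_t=P(U\le t\mid x),\quad v_t=P(-L\le t\mid x).$$
The conditional laws of $L$ and $U$ have no finite atoms, so Eq. (6) gives
$$\begin{aligned}P(A>t\mid x)&=\beta_t-\beta_tu_t+(1-\beta_t)v_{-t},\\ P(B>t+\lambda\mid x)&=\alpha_t-\alpha_tv_t+(1-\alpha_t)u_{-t}.\end{aligned}\tag{8}$$
Adding these and averaging under $P_\pi$ yields the exact identity
$$P_\pi(t<B\le t+\lambda)=E_\pi\big[\beta_tu_t+\alpha_tv_t-(1-\alpha_t)u_{-t}-(1-\beta_t)v_{-t}\big].\tag{9}$$

To compute $u_t$ and $v_t$, put
$$\begin{aligned}\kappa_t(x)&=E\big[W(x+X+(t+A)_+)-W(x+X)\big],\\ \nu_t(x)&=E\big[W(x+X)-W(x+X-(t+B)_+)\big].\end{aligned}$$
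Both are nondecreasing in $x$, by convexity. Given $X=x$, the number of $i>k$ with $q_i\le x+t$ is Poisson with mean $\kappa_t$. For $k=2$, the event $q_1>x+t$ is independent of this number and has probability $\nu_{-t}/\Lambda$. Therefore
$$u_t=1-e^{-\kappa_t}-(k-1)\kappa_te^{-\kappa_t}\frac{\nu_{-t}}\Lambda,\qquad v_t=(k-1)e^{-\kappa_{-t}}\frac{\nu_t}\Lambda.\tag{10}$$

*Existence.* We show that Eq. (1) has a solution with exponential tails, and that any such solution extends to a fixed point of Eq. (6) satisfying
$$P(|A|+|B|>s)\le Ce^{-cs},\qquad P(A\ge0)\ge c,\tag{11}$$
uniformly in $\lambda$. We will not need uniqueness.

Both recursions are weakly continuous on any family of laws with uniformly exponential tails. Indeed, outside an event of uniformly small probability, only points $\xi_i$ in a bounded interval affect the output, and there are no ties. It therefore suffices to solve truncated recursions with bounds that are uniform in the truncation, and then take a subsequential limit.

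*Step 1: a tail estimate.* Suppose that $Y\le V$, that $\Lambda_Y(s)=EW(s+Y)$ is finite, and that for $s\ge0$
$$P(V>s)\le Ce^{-\Lambda_Y(s)/2}+Ce^{-cs},\qquad P(Y\le-s)\le EW(V-s)+Ce^{-cs}.\tag{12}$$
We claim that:

(a) if $P(Y\ge-C)\ge c$, both right sides of Eq. (12) are at most $Ce^{-cs}$;

(b) in any case, $\Lambda_Y(0)\le C$.

Part (a) follows from $\Lambda_Y(s)\ge cW(s-C)$. For (b), let $-s_0$ be a median of $Y$ and let $s_1$ be a large constant. If $s_0\le s_1$, apply (a). Otherwise use $\Lambda_Y(s_0+s)\ge\max(\Lambda_Y(0),W(s)/2)$ to get
$$\tfrac12\le\int_0^\infty w(s)P(V>s_0+s)\,ds+Ce^{-cs_0}\le Ce^{-\Lambda_Y(0)/4}+Ce^{-cs_1}.$$
Choosing $s_1$ so that the last term is below $1/4$ proves (b).

*Step 2: Eq. (1).* Clip the output to $[-\theta,\theta]$. The Schauder–Tychonoff theorem gives a fixed point. It satisfies Eq. (12) with $Y=V=X$, by a Poisson tail bound and a union bound. By (b), $P(X>0)\ge e^{-\Lambda(0)}\ge c$, so (a) gives uniform exponential tails. Let $\theta\to\infty$. From now on we fix a solution $X$ with exponential tails.

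*Step 3: truncating Eq. (6).* Clip the outputs $A$ and $B$ to $[-\theta,\theta]$, where $\theta>1$. There is again a fixed point, with the given marginal for $X$. Put $V=\max(Y,Z)$.

Before clipping, the outputs $Y$ and $Z$ lie between $\min_i(\xi_i-V_i)$ and $\min_i^{[2k]}(\xi_i-Y_i)$. Clipping moves them toward $X$ and $X+\lambda$ respectively. So Eq. (12) holds, and its second bound holds for $Z$ as well. By (b),
$$\kappa_0(x)\le\Lambda_Y(x)\le C(1+x_+)^d.\tag{13}$$
By (a), all of Eq. (11) will follow once we show $P(A\ge0)\ge c$.

*Step 4: $P(A\ge0)\ge c$.* Clipping does not affect Eq. (9) at $t=0$. With $r=u_0+v_0$, that identity gives
$$E_\pi[(\alpha_0+\beta_0)\,r]\ge E_\pi r.\tag{14}$$

If $E_\pi r=0$, then $L\le0\le U$ almost surely. Taking negative parts in Eq. (6) gives $E_\pi A_-\le E_\pi B_-\le E_\pi(A+\lambda)_-$, which forces $A\ge0$.

Suppose instead that $E_\pi r>0$. The function $g=\min(1,\kappa_0+(k-1)\nu_0)$ is nondecreasing. By Eq. (10), $r\le(1+(k-1)/\Lambda)g$ everywhere, and $r\ge cg$ on $[0,1]$. Hence, for $x_1>0$,
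$$E_\pi[r;X<-x_1]\le g(0)\,E_\pi\Big[1+\frac{k-1}{\Lambda};X<-x_1\Big],\qquad E_\pi r\ge c\,g(0).$$
The formula for $f$ shows that $(k-1)/\Lambda$ is $P_\pi$-integrable. So for a large constant $x_1$ we have $E_\pi[r;X<-x_1]\le\frac14E_\pi r$. Eq. (14) then provides an $x\ge-x_1$ with $\alpha_0(x)+\beta_0(x)\ge\frac12$.

On $x\ge-x_1$, both $h(x)$ and $(E\,w(x+X)^2)^{1/2}$ are of order $(1+x_+)^{d-1}$. The Cauchy–Schwarz inequality therefore gives $P(A>0)+P(B>0)\ge c$.

If $P(B>0)\ge c$, then $\beta_0\ge c$ on a fixed unit interval far enough to the right. On that interval $P(A>0\mid x)\ge\beta_0e^{-\kappa_0}\ge c$, by Eq. (13). So $P(A\ge0)\ge c$ in every case, and Eq. (11) is proved.

For each $\lambda$ we fix one such solution. For $\lambda=0$ we take $A=B=0$.

*Two subgraphs of the tree.* This construction follows [1]. In the Poisson weighted infinite tree (PWIT) $T$, with root $o$, the edges from each vertex to its children have lengths forming an independent copy of $(\xi_i)$. By Kolmogorov's extension theorem, each vertex can send its parent a triple with the chosen law so that Eq. (6) holds everywhere. The recursion then defines the triples sent in the other direction.

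By the Mecke formula for Poisson processes, an expected sum over the edges at $o$ can be computed by joining two independent marked trees with an edge of length $\xi$ and integrating against $w(\xi)\,d\xi$. This measure is unchanged when the two ends are exchanged. We call that property *edge symmetry*.

Label the two triples on an edge 1 and 2, and define two sets of edges:

- The edge belongs to $M_0$ if $\xi<X_1+X_2$.
- An edge of $M_0$ belongs to $M_\lambda$ if $\xi+\lambda<Z_1+Z_2$.
- Any other edge belongs to $M_\lambda$ if $\xi<Y_1+Y_2$.

At any vertex, $M_0$ selects the indices $I=\{1,\dots,k\}$. The outgoing value $Z$ on an edge $i\in I$, or $Y$ on an edge $i\notin I$, equals $\min^{[k]}_{j\ne i}q_j$. So $M_\lambda$ selects the set $J$ of indices of the $k$ smallest $q_i$. Both subgraphs are thus $k$-regular.

Let $N=|I\setminus J|$, and let $D(\lambda)=EN/k$ be the fraction of edges changed. The inclusion rules give
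$$kD(\lambda)=E\big[W(X_1+X_2)-W\big(X_1+X_2-(B_1+B_2-\lambda)_+\big)\big],\tag{15}$$
where the two triples are independent. The Mecke formula also gives, for $g\ge0$,
$$E\sum_{i\le k}g(B_i)=E[\Lambda(X)g(B)].\tag{16}$$

## Mean-field MM and TSP

We now prove that
$$D(\lambda)\sim\frac{\gamma H}{k}\,\sigma\quad\text{as }\lambda\to0,\qquad\text{where }\sigma=\sqrt{\lambda H/G}.\tag{17}$$

*A conservation law.* At the root define
$$R=\sum_{j\in J\setminus I}\big[(p_j-p_{k+1})+(q_{(k)}-q_j)\big]+\sum_{i\in I\setminus J}\big[(p_k-p_i)+(q_i-q_{(k+1)})\big].$$
Every term in parentheses is nonnegative. The outgoing value of $A$ on an edge $j\in J\setminus I$ is $A^j=q_{(k+1)}-p_k$. The outgoing value of $B$ on an edge $i\in I\setminus J$ is $B^i=\lambda+p_{k+1}-q_{(k)}$. Each sum has $N$ terms, so
$$R=\sum_{j\in J\setminus I}(A_j-A^j)+\sum_{i\in I\setminus J}(B_i-B^i)+\lambda N.$$
These two sums are absolutely integrable by Eq. (11), and have mean zero by edge symmetry. Hence
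$$ER=k\lambda D(\lambda).\tag{18}$$

*The cubic estimate.* We always have
$$R\ge\min(p_{k+2}-p_{k+1},\ q_k-q_{k+2}).$$
If $k+2\in J$, this follows from the first sum defining $R$. If $k+2\notin J$ and $q_k>q_{k+2}$, then $k\in I\setminus J$ and $q_{k+2}\ge q_{(k+1)}$, so it follows from the second.

By Eq. (11) there is a constant $x_0$ such that, to the right of $x_0$, the points $p_i$ with $A_i\ge0$ have intensity at least $c$. Condition on $X=x\ge x_0$ and on $B_k$, and put
$$\tau=\frac{\min((B_k)_+,1)}{1+h(x+1)}.$$
Divide $(x,x+\tau]$ into quarters. The whole interval contains at most one point on average. So with probability at least $c\tau^2$, the first three quarters contain exactly one, zero and one points respectively, and the last of these has $A_{k+2}\ge0$. On that event $R\ge\tau/4$. Eq. (18) now gives
$$E[\tau^3;X\ge x_0]\le C\lambda D(\lambda).\tag{19}$$

Since $w$ is nondecreasing, $E[w(y+X);X\ge x_0]\ge P(X\ge x_0)\,h(y)$ for every $y$. Together with Eq. (7), this gives the first inequality in
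$$E_\pi B_+^{5/2}\le C\,E\big[h(X)(B_k)_+^{5/2};X\ge x_0\big]\le C\,E[\tau^3;X\ge x_0]^{5/6}.$$
The second is Hölder's inequality with exponents $6/5$ and $6$. It uses the fact that all moments of $X$ and $B_k$ are bounded uniformly in $\lambda$, by Eqs. (11) and (16).

By Eq. (15) and convexity, $kD(\lambda)\le2H\,E_\pi B_+$. Combining these bounds gives $D\le C(\lambda D)^{1/3}$. Therefore
$$D(\lambda)\le C\sigma,\qquad E_\pi B_+^{5/2}\le C\sigma^{5/2}.\tag{20}$$

We also need bounds without the weight $h$. Since $E\,h(X)^{-12/13}=\int h^{1/13}\Lambda^{k-1}e^{-\Lambda}dx<\infty$, Hölder's inequality gives the first of
$$\|B_+\|_{6/5}\le C\sigma,\qquad\|A_+\|_{11/10}\le C\sigma.\tag{21}$$
The second follows from the first, using $A\le\max_{i\le k}B_i$, Eq. (16), and Hölder's inequality again.

*Separation of scales.* Any sequence $\lambda\to0$ has a subsequence along which $(X,A/\sigma,B/\sigma)$ converges in law to some $(X,\hat A,\hat B)$ in $\mathbb R\times[-\infty,\infty)^2$. By Eqs. (11) and (21), uniformly for bounded $s$,
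$$\kappa_{\sigma s}(x)+\nu_{\sigma s}(x)\le C_s\,\sigma(1+|x|)^{d-1}.\tag{22}$$
In particular $u_{\sigma s}(x)$ and $v_{\sigma s}(x)$ tend to zero.

Take $s$ that is not an atom of $\hat A$ or $\hat B$. Put $a(x)=P(\hat A>s\mid X=x)$ and $b(x)=P(\hat B>s\mid X=x)$, and define the operator
$$Qg(x)=E[w(x+X)g(X)]/h(x).$$
Then $\alpha_{\sigma s}\to Qa$ and $\beta_{\sigma s}\to Qb$ pointwise. Integrating Eq. (8) against bounded continuous functions of $x$ and passing to the limit gives $a=Qb$ and $b=Qa$ almost everywhere.

By the symmetry of Eq. (7), $E_\pi[a(X)b(X_k)]$ then equals both $E_\pi a^2$ and $E_\pi b^2$. So
$$E_\pi\big(a(X)-b(X_k)\big)^2=0.$$
Thus $a(x)=b(x')$ for almost all pairs with $x+x'>0$, and $a$ and $b$ equal the same constant. We conclude that $\hat A$ and $\hat B$ have a common law, that of $\Delta$ say, and that each is independent of $X$. Eqs. (11) and (20) give $P(\Delta\ge0)\ge c$ and $E\Delta_+^{5/2}<\infty$.

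*The limit equation.* Define $F$ and $\phi$ from this $\Delta$. Eq. (21) supplies uniform integrability, so $\kappa_{\sigma s}/\sigma$ and $\nu_{\sigma s}/\sigma$ both converge to $h\,\phi(-s)$. By Eq. (10),
$$\frac{u_{\sigma s}}\sigma\to h\,\phi(-s),\qquad\frac{v_{\sigma s}}\sigma\to(k-1)\frac h\Lambda\,\phi(-s).$$
The sum of these limits has $P_\pi$-mean $(G/H)\phi(-s)$.

Put $t=\sigma s$ in Eq. (9), divide by $\sigma$, and integrate over an interval $[s_1,s_2]$ whose endpoints are not atoms. Since $\lambda/\sigma^2=G/H$, the left side tends to $(G/H)(F(s_1)-F(s_2))$. On the right, Eq. (22) justifies dominated convergence. The result is
$$F(s_1)-F(s_2)=\int_{s_1}^{s_2}\big[F(s)\phi(-s)-(1-F(s))\phi(s)\big]\,ds,$$
which is Eq. (2).

Since $F'\le0$, we have $1-F(s)\le\phi(-s)/\phi(s)$, which tends to zero as $s\to-\infty$. So $\Delta$ has no mass at $-\infty$. This proves existence for Eq. (2). By uniqueness, the law of $\Delta$ does not depend on the subsequence.

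Finally, divide Eq. (15) by $\sigma$. By independence and uniform integrability the limit is $E\,w(X_1+X_2)\cdot E(\Delta_1+\Delta_2)_+=H\gamma$. This proves Eq. (17).

## Finite instances

Take first $\ell_e=(n\omega_e)^{1/d}$, with $\omega_e$ exponential of mean 1. Limits in $n$ are in probability. Identify a solution with its indicator function. For functions on edges, write
$$\langle y,z\rangle_n=\frac2{kn}\sum_ey_ez_e,\qquad\langle y,z\rangle=\frac1k\,E\sum_{e\ni o}y_ez_e .$$
On the PWIT put $m_\lambda(e)=P(e\in M_\lambda\mid T)$ and $\bar\ell(\lambda)=\langle m_\lambda,\ell\rangle$, which is finite by Eq. (11). The values of $m_\lambda$ sum to $k$ at each vertex. By edge symmetry they do not depend on which end of the edge is the root.

*Local approximation.* The $K$-neighborhood of a vertex consists of the paths from it with at most $K$ edges, each of length at most $K$. For fixed $K$, the neighborhoods of any fixed number of vertices can be coupled to agree with those of independent PWITs with probability tending to 1 [3]. So averages of bounded local functions over vertices, or over edges of bounded length, converge to their PWIT expectations.

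Let $m$ be a convex combination of two of the $m_\lambda$. Let $m^K(e)$ be its conditional expectation given the $K$-neighborhoods of the ends of $e$, set to zero if $\ell_e>K$. Martingale convergence gives $\langle|m^K-m|,1+\ell\rangle\to0$.

Evaluate $m^K$ on the finite graph, using zero where the neighborhood is not a tree. Call the result $\hat m$ when $K=K_n\to\infty$ sufficiently slowly. By a diagonal argument:

- $\langle\hat m,\ell\rangle_n\to\langle m,\ell\rangle$ and $\langle\hat m,\hat m_0\rangle_n\to\langle m,m_0\rangle$;
- $\sum_v|\sum_{e\ni v}\hat m_e-k|=o(n)$;
- $\langle|\hat m-m^K|,1\rangle_n\to\langle|m-m^K|,1\rangle$ for each fixed $K$;
- the support of $\hat m$ has no cycle with fewer than $K_n$ edges.

*Lower bound.* For $0\le\lambda\le1$, uniformly over feasible $\mathbf x$,
$$\langle\mathbf x,\ell+\lambda\hat m_0\rangle_n\ge\bar\ell(\lambda)+\lambda(1-D(\lambda))-o(1).\tag{23}$$

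To prove this, note that $\mathbf x$ is $k$-regular. So for any vertex weights $\zeta_v$, writing edges as $uv$,
$$\langle\mathbf x,\ell+\lambda\hat m_0\rangle_n\ge\frac2n\sum_v\zeta_v-\big\langle(\zeta_u+\zeta_v-\ell-\lambda\hat m_0)_+,1\big\rangle_n.\tag{24}$$

On the PWIT take $\zeta_v=\frac12(q^v_{(k)}+q^v_{(k+1)})$. This is integrable, since it lies between $q_{(k)}$, which is distributed as $Y$, and $\min_i^{[2k+1]}(\xi_i-Y_i)$. Write $\ell^\lambda=\ell+\lambda1_{M_0}$. The inclusion rules give
$$\ell^\lambda_{uv}\le q^u_{(k)}+q^v_{(k+1)}\ \text{ on }M_\lambda,\qquad \ell^\lambda_{uv}\ge q^u_{(k+1)}+q^v_{(k)}\ \text{ off }M_\lambda.$$
Averaging over the two orders of $u$ and $v$ shows that $\zeta_u+\zeta_v-\ell^\lambda$ is nonnegative on $M_\lambda$ and nonpositive elsewhere. By edge symmetry,
$$2E\zeta_o-\big\langle(\zeta_u+\zeta_v-\ell^\lambda)_+,1\big\rangle=\langle1_{M_\lambda},\ell^\lambda\rangle=\bar\ell(\lambda)+\lambda(1-D(\lambda)).$$

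Now modify the left side in three steps.

1. Clip $\zeta$ to $[-\theta,\theta]$. This cannot increase any positive part, and changes $E\zeta_o$ arbitrarily little when $\theta$ is large.
2. Replace $\zeta$ and $1_{M_0}$ by their conditional expectations given $T$. By Jensen's inequality the expression does not decrease.
3. Approximate these by bounded local functions. The error is arbitrarily small, since only edges with $\ell\le2\theta$ contribute.

Using the resulting local weights in Eq. (24) proves Eq. (23).

*Upper bound.* Write $\omega_e=\min(\omega'_e/(1-\eta),\,\omega''_e/\eta)$, where $\omega'$ and $\omega''$ are independent exponential arrays and $\eta=\eta_n\to0$ sufficiently slowly. A prime marks a quantity computed from $\omega'$. We construct a feasible $\mathbf x$ with
$$\langle\mathbf x,\ell\rangle_n\le\langle m,\ell\rangle+o(1),\qquad\langle\mathbf x,\hat m_0'\rangle_n=\langle m,m_0\rangle+o(1).\tag{25}$$

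The first stage is rounding. Decrease $\hat m'$ by a total of $o(n)$ so that every vertex sum is at most $k$. Consider all $[0,1]$-valued functions on its support that have vertex sums at most $k$ and the same inner products with $1$, $\ell'$ and $\hat m_0'$. Choose an extreme point of this polytope.

Call a vertex *tight* if its sum is $k$ and it meets a fractional edge. It then meets at least two. At an extreme point, the number of fractional edges exceeds the number of tight vertices by at most 3. Counting degrees shows that all but at most 18 fractional edges join two tight vertices of fractional degree exactly 2. Set the exceptional edges to zero.

The remaining fractional edges form disjoint paths and long cycles, on each of which the values alternate between some $y$ and $1-y$. Set $O(n/K_n)$ more to zero, leaving paths of at most $K_n$ edges. Independently on each path, keep one of the two alternating classes, with probabilities $y$ and $1-y$. This preserves the three inner products in expectation, with variance $O(K_n^4/n)=o(1)$.

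We obtain a subgraph with degrees at most $k$ and with $kn/2-o(n)$ edges. For MM it is a matching with $2r$ uncovered vertices. For the TSP, deleting one edge from each cycle leaves $r\ge1$ paths covering all vertices, some possibly single points. In both cases $r=o(n)$, and the subgraph is independent of $\omega''$.

The second stage is patching. Choose $\lfloor n/4\rfloor$ vertex-disjoint edges of the subgraph whose ends all have degree $k$. From these form disjoint groups $S_1,\dots,S_r$ with $|S_j|=\lfloor n/(8\sqrt{jr})\rfloor$. For $j=r,\dots,1$, remove one edge $uv\in S_j$ and add two edges as follows.

- For MM, split the $2j$ uncovered vertices into halves. Join $u$ to a vertex in one half and $v$ to a vertex in the other.
- For the TSP with $j\ge2$, orient the $j$ paths, with $u$ preceding $v$. Join $u$ to the first vertex of a path, and $v$ to the last vertex of a path, neither path being the one containing $uv$. This leaves $j-1$ paths.
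- For the TSP with $j=1$, again with $u$ preceding $v$, join $u$ to the last vertex and $v$ to the first. This closes a tour.

At each step choose $uv$ and the new edges to minimize the added $\omega''$-weight. The edges inspected join a vertex of $S_j$ to a vertex that originally had degree below $k$, so none has been inspected before. Each $uv\in S_j$ therefore offers two independent exponential weights of rate at least $j/2$.

The best of these $|S_j|$ independent pairs has expected sum at most $C/(j\sqrt{|S_j|})$. Summing over $j$ gives $C\sqrt{r/n}$. Since $\ell_e\le1+n\omega''_e/\eta$, the added length is $o(n)$ when $\eta\to0$ slowly enough. The retained edges have $\ell_e\le(1-\eta)^{-1/d}\ell'_e$. This proves Eq. (25).

*General length laws.* Couple the lengths monotonically to $\omega_e$. This changes lengths by a factor $1+o(1)$ on edges with $\omega_e=o(1)$, and the construction uses only such edges. The proof of Eq. (23) is unchanged if $\ell$ is replaced by $\min(\ell,2\theta)$. So Eqs. (23) and (25) hold for every law allowed in the model.

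*Locating the optimum.* Eq. (23) at $\lambda=0$ and Eq. (25) show that $\langle\mathbf x^*,\ell\rangle_n\to\bar\ell(0)$ and that $\bar\ell(\lambda)\ge\bar\ell(0)$.

Take any feasible $\mathbf x$ with $\langle\mathbf x,\ell\rangle_n\to\bar\ell(0)$. Eq. (23) gives $\langle\mathbf x,\hat m_0\rangle_n\ge1-D(\lambda)-o(1)$ for every $\lambda>0$. Since $D(\lambda)\to0$,
$$\langle|\mathbf x-\hat m_0|,1\rangle_n=1+\langle\hat m_0,1\rangle_n-2\langle\mathbf x,\hat m_0\rangle_n\to0.\tag{26}$$
It follows that $\langle m_0,m_0\rangle=1=\langle m_0,1\rangle$. So $m_0=1_{M_0}$, and $\langle m_\lambda,m_0\rangle=1-D(\lambda)$.

Eq. (26) applies both to $\mathbf x^*$ and to the solution built from $m=m_0$. By Eq. (25), the latter is also within $o(1)$ of $\hat m_0'$. We may therefore replace $\hat m_0$ in Eq. (23), and $\hat m_0'$ in Eq. (25), by $\mathbf x^*$.

*The cubic law.* Put $\Gamma(\lambda)=\lambda D(\lambda)-\bar\ell(\lambda)+\bar\ell(0)$. Eq. (23) now says that every feasible solution satisfies
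$$\varepsilon_n(\mathbf x)\ge\lambda\,\delta_n(\mathbf x)-\Gamma(\lambda)-o(1).\tag{27}$$
Apply this to the solution built from $m_{\lambda'}$. It gives $\Gamma(\lambda)\ge\Gamma(\lambda')+(\lambda-\lambda')D(\lambda')$ for all $\lambda,\lambda'\in[0,1]$. Hence $D$ is nondecreasing and $\Gamma(\lambda)=\int_0^\lambda D$.

Fix $0<\delta<D(1)$ and let $\lambda_0=\inf\{\lambda:D(\lambda)>\delta\}$. Choose $\lambda_1<\lambda_0\le\lambda_2$ arbitrarily close to $\lambda_0$, with $D(\lambda_1)\le\delta<D(\lambda_2)$. Apply Eq. (25) to a mixture of $m_{\lambda_1}$ and $m_{\lambda_2}$ whose changed fraction is slightly above $\delta$. Its excess cost is arbitrarily close to $\lambda_0\delta-\Gamma(\lambda_0)$, and Eq. (27) gives the matching lower bound. So
$$\varepsilon_n(\delta)\to\varepsilon(\delta)=\lambda_0\delta-\int_0^{\lambda_0}D(\lambda)\,d\lambda.$$

By Eq. (17), $D(\lambda)\sim b\sqrt\lambda$ with $b^2=\gamma^2H^3/(k^2G)$. Thus $\lambda_0\sim\delta^2/b^2$ and $\varepsilon(\delta)\sim\delta^3/(3b^2)$. This is Eq. (3), and the theorem is proved. ∎

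## Discussion

The penalized recursion is due to Aldous and Percus [4] and to Pagnani, Parisi and Ratiéville [6]. Both papers obtained the exponent by simulation, and the second explicitly left the analytic study undone. The survey [7] lists the exponent as nonrigorous. Aldous, Bordenave and Lelarge [8] proved exponent 2 for spanning trees and studied a dynamic programming model.

For MM, the closest rigorous result is Aldous's asymptotic essential uniqueness theorem for the assignment problem in $d=1$ [1]. It shows that the excess cost is positive for each $\delta>0$, but gives no rate. Recent work on that problem addresses the fluctuations of the optimal cost and the free energy [9]. We know of no earlier proof of the cubic upper or lower bound, and no earlier derivation of Eq. (2) or of the constant in Eq. (3).

Several tools above are borrowed:

- Eq. (1) originates with Mézard, Parisi and Krauth [10]. Existence and uniqueness are known for MM [1, 11] and for the TSP in $d=1$ [12].
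- The passage from an invariant solution on the tree to a fractional solution on the finite graph goes back to Aldous [13].
- Enriquez, Liu, Ménard and Perchet [14] extend that approach to matchings on other trees, starting from an arbitrary cavity fixed point.
- The link between message passing and linear programming duality appears in [15].
- Patching into a tour is in the tradition of Karp and Frieze [16].

The new steps are the identities (9) and (18), the cubic estimate, and the scaling limit.

The theorem can be compared with Table 1 of [4]. For MM in $d=1$, Eq. (17) reads $D(\lambda)\sim\gamma\sqrt{3\lambda/8}$. The tabulated value $0.112$ at $\lambda=0.02$ suggests $\gamma\approx1.3$, and so $\varepsilon(\delta)\approx0.5\,\delta^3$. This is only a reading of their data, since we have not evaluated $\gamma$ numerically.

The amplitude 2.3 fitted in [4] cannot be correct in the stated normalization, because Eq. (5) bounds the amplitude by $4/3$. The discrepancy is visible in the table itself. A penalized optimum must satisfy $\varepsilon\le\lambda\delta$, whereas the last row has $\varepsilon=0.089$ and $\lambda\delta=0.068$.

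## Conclusions

For mean-field MM and TSP in every pseudo-dimension $d\ge1$, the limiting cost of changing a small fraction $\delta$ of the optimum is asymptotic to a constant times $\delta^3$. The exponent comes from a balance between the drift caused by the penalty and the jumps caused by competing edges. The problem and the dimension enter only through $k$, $G$ and $H$.

The proof uses the convexity of $W$ and the independence of the edge lengths. It does not cover $0<d<1$ or the Euclidean models in $d\ge2$, for which the evidence in [4] remains numerical.
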